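\documentclass[a4paper]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\title{Quasi-morphisms and fragmentation norms on small symplectic balls}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}

\DeclareMathOperator{\Ham}{Ham}
\DeclareMathOperator{\Cal}{Cal}
\DeclareMathOperator{\Ru}{Ru}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\scl}{scl}
\DeclareMathOperator{\rot}{rot}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\sD}{\mathsf{D}}
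\newcommand{\sd}{\mathsf{d}}
\newcommand{\st}{\mathsf{t}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}

\begin{document}

\begin{abstract}
On a symplectic manifold of sufficiently large dimension, we determine the restriction to a small ball of every homogeneous quasi-morphism on the Hamiltonian diffeomorphism group: it is a multiple of the Ruelle invariant plus a homomorphism. No continuity is assumed. As applications, on such a ball the stable commutator length is proportional to the absolute value of the Ruelle invariant, and every fragmentation norm grows sublinearly on cyclic subgroups. These statements fail in dimension two.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{Background and definitions}

Write $\Ham(M)$ for the group of compactly supported Hamiltonian diffeomorphisms of a connected symplectic manifold $M$. For a non-empty open set $U\subset M$, the \emph{fragmentation norm} $\|\phi\|_U$ is the least number of conjugates of elements of $\Ham(U)$ whose product is $\phi$. It is finite by Banyaga's work \cite{Ba}. A function $\mu$ on a group is a \emph{homogeneous quasi-morphism} if $\mu(f^k)=k\mu(f)$ for all $k\in\Z$ and
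\[
c(f,g)=\mu(fg)-\mu(f)-\mu(g)
\]
is bounded. The supremum of $|c|$ is the \emph{defect} $\Delta$ of $\mu$.

Quasi-morphisms and their partial versions give the standard lower bounds for fragmentation norms \cite{EP,BIP}. Kawasaki and Orita \cite{KO} used them to turn disjoint superheavy sets into bi-Lipschitz copies of $\R^N$ in $(\Ham(M),\|\cdot\|_U)$. Superheavy sets are large, so this method does not see the diffeomorphisms supported in a small ball. Yet those are the ones that matter for the simplicity problem for homeomorphism groups, as Le Roux \cite{LR} and Entov, Polterovich and Py \cite{EPP} showed for the disc.

In dimension two, small balls carry a rich theory. The quasi-morphisms of Gambaudo and Ghys \cite{GG} span an infinite-dimensional space on every disc. Link spectral invariants give further quasi-morphisms at every scale, and they disprove simplicity \cite{CGHMSS}; see also \cite{CGHS,PS}. Mak, Seyfaddini and Smith \cite{MSS} proposed a way to construct such invariants in higher dimensions and left their existence open.

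In higher dimensions, the examples that we know have only two kinds of local behavior. The Floer-theoretic quasi-morphisms of \cite{EP,BEP} restrict on small balls to multiples of the Calabi homomorphism $\Cal$. Barge and Ghys \cite{BG} extended the Ruelle invariant $\Ru$ \cite{Ru} to balls of any dimension, and Shelukhin \cite{Sh} showed that his quasi-morphism is locally a combination of $\Ru$ and $\Cal$. We prove that nothing else can occur when the dimension is large.

\subsection{Principal results}

Let $B(r)\subset\R^{2n}$ be the open ball of radius $r$, and let $Q=(0,1)^{2n}$.

\begin{theorem}\label{thm:main}
There is an integer $n_0\geq2$ such that for each $n\geq n_0$ there is $R>1$ with the following property. For every homogeneous quasi-morphism $\mu$ on $\Ham(B(R))$, there are $\beta\in\R$ and an additive map $\mathfrak a\colon\R\to\R$ such that
\[
\mu=\beta\Ru+\mathfrak a\circ\Cal\quad\text{on }\Ham(B(1)).
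\]
\end{theorem}

The ratio $R$ does not depend on $\mu$. Some room is necessary, because $\Ham(B(1))$ itself has infinitely many independent quasi-morphisms \cite{BEP}. We do not compute $n_0$.

The proof has two parts. The first characterizes the Ruelle invariant in every dimension at least four. Call a homogeneous quasi-morphism on $\Ham(Q)$ \emph{diffuse} if for every $\varepsilon>0$ there is $v>0$ such that $|c(f,g)|\leq\varepsilon$ whenever $\vol(\supp f\cup\supp g)<v$.

\begin{theorem}\label{thm:diffuse}
Let $n\geq2$. Every diffuse homogeneous quasi-morphism on $\Ham(Q)$ has the form $\beta\Ru+\mathfrak a\circ\Cal$.
\end{theorem}

The second part is a packing theorem, which forces diffuseness.

\begin{theorem}\label{thm:pack}
For $n\geq n_0$ there is a ball $B\supset\overline Q$ with the following property. If $K\subset Q$ is compact, $\R^{2n}\setminus K$ is connected and $\vol K<1/N$, then $K$ has $N$ pairwise disjoint images under $\Ham(B)$.
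\end{theorem}

Several ideas in the proofs come from earlier work. Handles of a base surface are traded for commutators and area in \cite{LS,Ed2}, and handles give embeddings in \cite{Gu}; see also \cite{OAI} on ball packings in higher dimensions. The shears in Section \ref{sec:surfaces} follow Chekanov \cite{Ch}, Lemma \ref{lem:reservoir} is a version of multiple folding \cite{Sc}, and the exchanges of cubes in Lemma \ref{lem:approx} follow Katok \cite{Ka}. No Floer theory is used.

Sections \ref{sec:handles} and \ref{sec:pack} prove Theorem \ref{thm:pack}. Section \ref{sec:main} proves Theorems \ref{thm:diffuse} and \ref{thm:main}.

\section{Applications}\label{sec:app}

Let $M$ be a connected symplectic manifold of dimension $2n\geq2n_0$. A \emph{small ball} is the image of $B(r)$ under a symplectic embedding $B(4Rr)\to M$, with $R$ as in Theorem \ref{thm:main}. The corollaries below are proved in Section \ref{sec:cor}.

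\subsection{Closed manifolds}

\begin{corollary}\label{cor:closed}
If $M$ is closed, every homogeneous quasi-morphism on $\Ham(M)$ restricts on each small ball to a real linear combination of $\Cal$ and $\Ru$.
\end{corollary}

In particular, the quasi-morphisms of \cite{GG,CGHMSS} have no analogues on small balls in these dimensions.

\subsection{Commutator length and fragmentation norms}

\begin{corollary}\label{cor:scl}
For each small ball $B\subset M$ there is $C\geq0$ such that the stable commutator length in $\Ham(M)$ satisfies
\[
\scl(\phi)=C\,|\Ru(\phi)|
\]
for all $\phi\in\Ham(B)$ with $\Cal(\phi)=0$. If $M$ is a ball, then $C>0$.
\end{corollary}

\begin{corollary}\label{cor:frag}
Let $B\subset M$ be a small ball and $U\subset M$ any non-empty open set. Then $\|\phi^k\|_U/k\to0$ as $k\to\infty$, for every $\phi\in\Ham(B)$.
\end{corollary}

Thus a bi-Lipschitz homomorphism as in \cite{KO} can never take values in $\Ham(B)$, however small $U$ is. On $S^2$, differences of link quasi-morphisms \cite{CGHMSS} show that every disc supports maps whose fragmentation norm grows linearly, once $U$ is small enough.

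\subsection{Lagrangian packings}

\begin{corollary}\label{cor:lag}
Every closed Lagrangian submanifold of a small ball has arbitrarily many pairwise disjoint Hamiltonian images in $M$.
\end{corollary}

Infinite packings were known for special tori, starting with \cite{Ch}; see \cite{BCC} for a survey. The links sought in \cite{MSS} have components with finite packing number, so these components cannot lie in small balls.

\section{Preliminaries}

\subsection{Quasi-morphisms}

A homogeneous quasi-morphism is conjugation invariant and additive on commuting elements. Its defect equals $\sup|\mu([f,g])|$. Moreover, $\scl(\phi)=\sup_\mu|\mu(\phi)|/2\Delta(\mu)$, where $\mu$ runs over homogeneous quasi-morphisms with non-zero defect \cite{Bav}.

\begin{lemma}\label{lem:qm}
\begin{enumerate}
\item The defects of $\mu$ on a subgroup $H$ and on $[H,H]$ are equal.
\item If $\mu$ has defect at most $\varepsilon$ on the subgroup generated by $f^ief^{-i}$, $0\leq i<k$, then $|c(e,f)|\leq\varepsilon+\Delta/k$.
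\end{enumerate}
\end{lemma}

\begin{proof}
For (1), $[f^k,g]$ is a product of $k$ conjugates of $[f,g]$, and $|\mu([f^k,g])|\leq\Delta$. Let $k\to\infty$. For (2), use $(ef)^k=\bigl(\prod_{i<k}f^ief^{-i}\bigr)f^k$.
\end{proof}

\subsection{The Calabi and Ruelle invariants}

Let $X$ be an open ball or cube in $\R^{2n}$, $n\geq2$. The homomorphism $\Cal$ integrates a generating Hamiltonian over $[0,1]\times X$. Its kernel is the commutator subgroup of $\Ham(X)$ and is perfect \cite{Ba}.

For $f\in\Ham(X)$, lift $df$ to a map into $\widetilde{\Sp}(2n,\R)$ that equals the identity near $\partial X$. Compose it with the homogeneous Maslov quasi-morphism and integrate over $X$. The homogenization of the result is $\Ru$ \cite{BG}. The lift is central outside $\supp f$, so $\Ru$ is diffuse.

For a radial Hamiltonian $F(s)$, where $s=\pi|z|^2$, the two invariants are non-zero multiples of
\begin{equation}\label{eq:radial}
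\int F(s)s^{n-1}\,ds\quad(\Cal)\qquad\text{and}\qquad\int F(s)s^{n-2}\,ds\quad(\Ru).
\end{equation}
In particular $\Ru$ does not vanish on $\ker\Cal$, so it is not a homomorphism.

\subsection{Connections}

Let $(X,\omega)$ be symplectic and let $(\Sigma,\sigma)$ be a surface with an area form. A \emph{connection} is a $1$-form $A$ on $\Sigma$ with values in $C_c^\infty(X)$, regarded as a $1$-form on $X\times\Sigma$. Put $\omega_A=\omega+\sigma+dA$. The top power of $\omega_A$ is a constant multiple of $\omega^{\dim X/2}\wedge(\sigma+F_A)$, where $F_A$ is the curvature. Thus $\omega_A$ is symplectic when $\sigma+F_A>0$.

If $A=\sum f_j\alpha_j$ with Poisson commuting $f_j$, then $F_A=\sum f_j\,d\alpha_j$. Curvature is also additive for connections pulled back from different factors of $X$. If $\sigma=ds\wedge d\theta$ and $A=f(x)\rho(s)k(\theta)\,d\theta$ with $1+f\rho'k>0$, then
\begin{equation}\label{eq:straight}
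(x,s,\theta)\mapsto\bigl(x,\ s+f(x)\rho(s)k(\theta),\ \theta\bigr)
\end{equation}
takes $\omega_A$ to the product form. Circles have length one throughout.

We use Edtmair's smooth version of Banyaga's theorem. Write $\Ham^0$ for $\Ham$ on a closed manifold and for $\ker\Cal$ on an open one.

\begin{theorem}[{\cite[Theorem 1.1 and Corollary 1.6]{Ed1}}]\label{thm:ed}
Let $X$ be connected. Let $U=X$ if $X$ is closed, and let $U$ be a relatively compact open subset otherwise. There are an integer $m_0$, a $C^\infty$-neighborhood $\mathcal N$ of the identity in $\Ham^0(U)$, and a smooth map $\Psi=(u_j,v_j)_{j\leq m_0}\colon\mathcal N\to\Ham^0(X)^{2m_0}$ with $\phi=\prod_j[u_j(\phi),v_j(\phi)]$.
\end{theorem}

\begin{lemma}\label{lem:flat}
Let $X$ be $\T^2$ or an open cube. Let $F_\xi\in C_c^\infty(X)$ have mean zero and depend smoothly on $\xi$ in a compact disc. There are a compact connected surface $\Sigma'$ with one boundary circle, a smooth function $\chi\colon[0,1]\to[0,1]$ with $\chi(0)=0$ and $\chi(1)=1$, and a smooth family of flat connections $A_{\xi,\tau}$ on $\Sigma'$ such that
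\[
A_{\xi,0}=0,\qquad A_{\xi,\tau}=\chi(\tau)F_\xi\,d\theta\ \text{ near }\partial\Sigma'.
\]
Either orientation of $\theta$ may be prescribed.
\end{lemma}

\begin{proof}
Choose $l$ so that the time-one maps $\phi$ of $\pm tF_\xi/l$, $0\leq t\leq1$, lie in $\mathcal N$. Append to the tuple $\Psi(\phi)$ the tuple $\Psi(\mathrm{id})$ in reverse order, and repeat the result $l$ times. This gives a smooth family of representations $\pi_1(\Sigma')\to\Ham^0(X)$ whose boundary monodromy is that of $tF_\xi\,d\theta$.

At $t=0$, each block is a tuple followed by its reverse. It can therefore be deformed to the trivial tuple with the boundary monodromy staying trivial. Concatenate the two deformations to get a family indexed by $\tau\in[0,1]$.

We obtain a bundle over $\Sigma'\times[0,1]$, depending on $\xi$, which is flat along $\Sigma'$. It has prescribed trivializations over $(\Sigma'\times\{0\})\cup(\partial\Sigma'\times[0,1])$. This set is a deformation retract of the base, so the trivializations extend. In the extended trivialization, the flat connections have the required form.
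\end{proof}

\section{Surfaces of large genus in a fixed ball}\label{sec:handles}

\begin{theorem}\label{thm:handles}
There is $n_0$ with the following property. For $n\geq n_0$, a cube $X\subset\R^{2n-2}$ and a square $E\subset\R^2$, there is a ball $B\subset\R^{2n}$ such that for every $k$ one can find a compact connected surface $\Sigma_k\supset E$ of genus at least $k$ and a symplectic embedding $X\times\Sigma_k\to B$ that extends the inclusion of $X\times E$.
\end{theorem}

We introduce relations between cut-off functions that can be realized by connections. Then we show that a cut-off function near a graph of genus two is at most zero modulo these relations. The reason is that a fixed number of handles can serve $m$ commuting factors at once, and each factor contributes a definite gain.

\subsection{Relations between cut-off functions}

A \emph{framed manifold} is a symplectic manifold with a primitive $\lambda$ of its form and a stable trivialization of its symplectic tangent bundle. An open embedding is \emph{framed} if it preserves primitives up to exact forms and trivializations up to homotopy.

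Fix a dimension. Consider sequences $f=(f_\nu)$ of smooth functions on a framed manifold, with supports in a common compact set. Form the free abelian group on symbols $[f]$, and give it the smallest translation-invariant preorder in which the following hold. An equality means an inequality in both directions.
\begin{itemize}
\item[(R1)] $[f+g]=[f]+[g]$ if $\{f_\nu,g_\nu\}=0$.
\item[(R2)] $[f\circ h]=[f]$ if $h$ is a framed embedding, independent of $\nu$, and the supports of the $f_\nu$ lie in a compact subset of its image.
\item[(R3)] $[(f_\nu\circ h_\nu)]=[f]$ if the $h_\nu$ are generated by Hamiltonians supported in a common compact set.
\item[(R4)] $[f]\leq[g]$ if $\limsup_\nu\max(f_\nu-g_\nu)\leq0$.
\end{itemize}
By (R4), finitely many terms and uniformly small errors do not matter. In particular, a sequence of continuous functions has a class, defined by smoothing. Also,
\begin{equation}\label{eq:odd}
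[f]=0\quad\text{if }f\circ h=-f\text{ for some }h\text{ as in (R2)},
\end{equation}
because $[f]=[f/2]+[f/2]=[f/2]+[-f/2]$.

\begin{proposition}\label{prop:realize}
Let $w_\nu\geq0$ be functions on $V$ with $[w]\leq0$, and let $V_0\subset V$ be compact. There are a framed manifold $W$ of dimension $\dim V+2$ and a compact set $C\subset W$ such that, for every $N$ and all large $\nu$, the set
\[
\{(x,s,\theta)\in V_0\times\R\times S^1\mid-1\leq s\leq Nw_\nu(x)\}
\]
embeds symplectically in $C$. The embedding is independent of $N$ and $\nu$ on $\{s\leq0\}$.
\end{proposition}

\begin{proof}
The hypothesis uses finitely many relations. To each we attach a fibration over a surface, with a connection depending on $t\geq0$. Its boundary circles are incoming or outgoing and are labelled by the symbols in the relation. Near a circle labelled $[f]$, the connection is $tf_\nu\,d\theta$.

For (R1), take a pair of pants with $A=t(f_\nu\alpha+g_\nu\alpha')$, where $\alpha,\alpha'$ are suitable closed forms. For (R2), glue two trivial fibrations over cylinders along an open overlap, using $h$. For (R3), take a cylinder and pull back $\omega_{tf_\nu d\theta}$ by $(x,s,\theta)\mapsto(h_\nu^s(x),s,\theta)$, where $h^s_\nu$ is the given isotopy. These three blocks are flat. For (R4), take a cylinder with
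\[
A=t\bigl((1-\rho(s))f_\nu+\rho(s)g_\nu\bigr)d\theta,
\]
where $\rho$ increases from $0$ to $1$. For $t\leq N$ and large $\nu$, we have $\sigma+F_A>0$.

Add one more cylinder, $-2<s\leq2$, with a free end at $s=-2$ and $A=tw_\nu\rho(s)\,d\theta$. Here $\rho=0$ for $s\leq0$ and $\rho=1$ for $s\geq1$.

In the free abelian group, the sum of the outgoing labels equals the sum of the incoming labels. So we may glue the circles in pairs. Let $W$ be the part lying over the component of the base that contains the extra cylinder. Give it the form $\omega_0$ that is a product on each piece. The base is an open surface, so it is exact and parallelizable. The fibers are glued by framed maps. Hence $W$ is framed, and it does not depend on $\nu$.

First turn on the isotopies in the blocks (R3), with $t=0$. Then increase $t$ to $N$. This is a path of symplectic forms $\omega_0+dA_\tau$. The forms $A_\tau$ are supported in a fixed compact set and vanish on the part $s\leq0$ of the extra cylinder. Moser's theorem and \eqref{eq:straight}, applied to that cylinder, give the embedding.
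\end{proof}

\subsection{Surfaces with parameters}\label{sec:surfaces}

Let $\Lambda$ be a small open disc of parameters $\xi=(b,y)$ with $0<4y<b$. Fix $\kappa\in C_c^\infty(\Lambda)$, with $\kappa\geq0$ and $\kappa=1$ on some open set. On $\T^2=\R^2/\Z^2$ fix a circle bundle with curvature $dp\wedge dq$ and trivial holonomy along $\{p=0\}$. For an integer $m$ to be chosen, let $(P,\vartheta)$ be the tensor product of its pull-backs to $(\T^2)^m$. Put $Y=P\times S^1\times\Lambda$, with primitive $b\vartheta+y\,d\varphi$, where $\varphi\in S^1$.

Let $S$ be an open oriented surface with a trivialization of $TS$ and a smooth family of $1$-forms $\lambda_\xi$ with $d\lambda_\xi>0$. Put
\[
V(S)=S\times Y,\qquad\lambda=\lambda_\xi+b\vartheta+y\,d\varphi.
\]
Rotating the fiber of $P$ and the circle $S^1$ gives a free torus action with moment map $\xi$. The reduced spaces are $S\times(\T^2)^m$, where each torus has area $b$. Hence $TV(S)\cong TS\oplus\C^m\oplus\C^2$. We frame $V(S)$ using this splitting, twisted once along the circle $\varphi$ in the last summand. The sign of the twist is that of the constant framing of a planar annulus with polar coordinates $(y,\varphi)$.

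For functions $f_\nu$ on $S\times(\T^2)^m\times\Lambda$, we write $[f]$ for the class of $\kappa f$ on $V(S)$. Relations (R1), (R3) and (R4) can be checked on the reduced spaces, with smooth dependence on $\xi$. For (R2), define the \emph{period} of an immersed loop $\gamma$ in $S$ as
\[
\int_\gamma\lambda_\xi-y\rot(\gamma)\pmod{b\Z},
\]
where $\rot$ is the rotation number in the given trivialization.

\begin{lemma}\label{lem:lift}
A smooth family of area-preserving embeddings $h_\xi\colon S'\to S$ that preserves periods lifts to a framed embedding $V(S')\to V(S)$.
\end{lemma}

\begin{proof}
There are maps $u,v\colon S'\to S^1$ such that $h_\xi^*\lambda_\xi-\lambda'_\xi+b\,du+y\,dv$ is exact and $[v]=\rot-\rot\circ h_\xi$. Lift $h_\xi$ by letting $(u,v)$ act on the torus fibers. The changes of trivialization caused by $h_\xi$ and by $v$ have opposite degrees, so they cancel stably. The primitives now differ by $dk+k_1\,db+k_2\,dy$ for invariant functions $k,k_1,k_2$. Acting further by $(k_1,k_2)$ changes this to $d(k+bk_1+yk_2)$.
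\end{proof}

The circle bundle is trivial over a disc or an annulus in $\T^2$. So the same proof applies to maps of such subsurfaces of a torus factor. Exchanging two surface factors is also framed.

On $\C$ take $\lambda=s\,d\theta$, where $s=\pi|z|^2$, and the constant trivialization. The circle $\{s=u\}$ has period $u-y$. In $\T^2$, the circle $\{p=u\}$ has period $bu$. Thus the following maps of planar annuli preserve periods:
\begin{equation}\label{eq:maps}
(s,\theta)\mapsto(s+b,\theta),\qquad(s,\theta)\mapsto(2y+jb-s,-\theta)\quad(j\in\Z),
\end{equation}
and, for annuli of area less than $b$,
\begin{equation}\label{eq:totorus}
(s,\theta)\mapsto(p,q)=\bigl((s-y)/b,\ \theta\bigr)\in\T^2.
\end{equation}

\subsection{Classes of discs and surfaces}

Choose a smooth non-increasing function $\ell$ with $\ell=1$ on $(-\infty,-2]$ and $\ell=0$ on $[-1,\infty)$. Put $\ell_\nu(s)=\ell(\nu^{-1}\log s)$ for $s>0$, and $\ell_\nu(s)=1$ for $s\leq0$. For each $C>0$,
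\begin{equation}\label{eq:log}
\sup_s|\ell_\nu(Cs)-\ell_\nu(s)|\to0.
\end{equation}
Put $\eta_\nu(s)=\frac12\bigl(\ell_\nu(s)+1-\ell_\nu(-s)\bigr)$. Then $\eta_\nu\leq\ell_\nu$ and $\eta_\nu(s)+\eta_\nu(-s)=1$. For a positive function $u$ of $\xi$, define classes on $\C$ by
\[
\sD(u)=[\ell_\nu(s-u)],\qquad\sD^\circ(u)=[1-\ell_\nu(u-s)],\qquad\sd=[\eta_\nu(s-y)].
\]
By (R1),
\begin{equation}\label{eq:half}
\sD(y)+\sD^\circ(y)=2\sd.
\end{equation}
By \eqref{eq:odd} and \eqref{eq:maps}, $\sd$ is the class of any function $\psi(s)$ that equals $1$ for $s\leq y/2$ and satisfies $\psi(s)+\psi(2y-s)=1$.

If $k(s)$ has compact support in $s>0$ and $\sum_jk(s+jb)=0$, then $k(s)=K(s+b)-K(s)$ for another compactly supported function $K$. Hence $[k]=0$. Let $\st$ be the common class of the functions with $\sum_jk(s+jb)=1$. Then
\begin{equation}\label{eq:per}
\sD(u+b)=\sD(u)+\st,\qquad[\eta_\nu(s-y-jb)]=\sd+j\st\quad(j\geq0).
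\end{equation}

Let $Z\subset S$ be a finite union of smooth arcs and smoothly bounded compact regions, meeting at non-zero angles. Put $f_Z=\ell_\nu(\dist(\cdot,Z))$ and $[Z]=[f_Z]$.

\begin{lemma}\label{lem:disc}
Up to uniformly small errors, the following functions are push-forwards, by families of area-preserving embeddings of discs, of the functions defining $\sD(u)$ and $\sD^\circ(u)$ respectively:
\begin{enumerate}
\item $f_Z$, where $Z$ is contractible and has area $u>0$;
\item $1_O\cdot(1-f_{\partial O})$, where $O$ is a relatively compact open disc of area $u$ with piecewise smooth boundary.
\end{enumerate}
\end{lemma}

\begin{proof}
Just outside $Z$, or just inside $\partial O$, choose a smooth function without critical points that is comparable to the distance. Its level sets are nested circles. The area that they enclose differs from $u$ by an amount comparable to the distance. By \eqref{eq:log}, we may replace the distance by this area difference. Take action-angle coordinates on the compact annulus where the resulting function varies, and extend them over the inner disc by Moser's theorem.
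\end{proof}

Two area-preserving embeddings of a closed disc in a connected surface are Hamiltonian isotopic, also in families over $\Lambda$. So $[Z]=\sD(u)$ in case (1). Apply this to two disjoint discs joined by an arc, and use (R4):
\begin{equation}\label{eq:super}
\sD(u)+\sD(u')\leq\sD(u+u').
\end{equation}
With \eqref{eq:per}, this gives $\sD(b)\leq\st$. Hence
\begin{equation}\label{eq:Jb}
\sD(jb)\leq j\st\qquad(j\geq1).
\end{equation}

\begin{lemma}\label{lem:genus}
Let $\Sigma\subset S$ be a compact connected surface of area $u$ and genus $g$, with one boundary circle. Suppose that it is cut into a connected planar surface by $g$ disjoint circles of period zero. Then $[\Sigma]=\sD(u+2gy)-2g\sd$.
\end{lemma}

\begin{proof}
Near each of the circles, subtract from $f_\Sigma$ a narrow even bump function $k$ of the normal area coordinate, with $k=1$ near $0$. Each bump has class $[k(s-y)]$. Let $f'$ be the remainder.

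Embed the cut surface in $\C$ as a round disc of area $u+2gy$ with $2g$ round holes of area $y$, matching the area coordinates along the boundary. The circles around the holes generate homology and have period zero on both sides. So Lemma \ref{lem:lift} applies.

The function defining $\sD(u+2gy)$ is, up to a small error, the sum of $f'$ and $2g$ functions that commute with it. In polar coordinates about a hole, such a function equals $1$ for $s\leq y$ and $k(s-y)$ for $s\geq y$. Subtracting $k(s-y)/2$ leaves a function of class $\sd$. Thus
\[
\sD(u+2gy)=[f']+2g\sd+g[k(s-y)]=[\Sigma]+2g\sd.\qedhere
\]
\end{proof}

\subsection{The basic inequality}

Choose $\psi\colon[0,\infty)\times\Lambda\to[0,1]$ with $\psi(x)=1$ for $x\leq y/2$, $\psi(x)=0$ for $x\geq3y/2$, and $\psi(x)+\psi(2y-x)=1$. Regard $x$ as the radial area coordinate on a disc of area $2y$ in the torus of area $b$, and extend $\psi$ by zero. Then $\int\psi=y$. So
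\[
H=2y-2b\psi
\]
has mean zero on the torus. Put $a=3b-y$, and let $H_i$ be the function $H$ on the $i$-th torus factor.

\begin{lemma}\label{lem:gain}
On $V(\C)$, we have $[\eta_\nu(s-H_i-a)]=3\st-\sd$.
\end{lemma}

\begin{proof}
Put $s_0=y+2b$ and $\eta^\pm=\eta_\nu(s-s_0\mp b)$. The function in question is $F=\eta_\nu(s-s_0-b+2b\psi)$. Let $F'=(1-\psi)\eta^++\psi\eta^-$.

The reflection $(x,s)\mapsto(2y-x,2s_0-s)$, with both angles reversed, is framed by \eqref{eq:maps}. It takes $F$ to $1-F$ and $F'$ to $1-F'$. The difference $F-F'$ is supported in a product of annuli. By \eqref{eq:odd} and \eqref{eq:per},
\[
[F]=[F']=\sd+3\st-[\psi(x)(\eta^+-\eta^-)].
\]
Split $\eta^+-\eta^-$ into functions of $s$ supported in annuli of area less than $b$. Map each annulus to the $i$-th torus by \eqref{eq:totorus}, and map the disc carrying $\psi$ to $\C$. The translates of $\eta^+-\eta^-$ by $b\Z$ add up to $2$. So the images add up to the function $2\psi$ on $\C$, whose class is $2\sd$.
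\end{proof}

\begin{proposition}\label{prop:wall}
For some $m$ there are a surface $S_1$, with primitive independent of $\xi$, and a connected graph $\Gamma\subset S_1$ with a regular neighborhood of genus two, such that $[\Gamma]\leq0$.
\end{proposition}

\begin{proof}
Apply Lemma \ref{lem:flat} to $H/b$ on $\T^2$, and multiply the connections by $b$. Let $g_0$ be the genus of the resulting surface $\Sigma'$. It does not depend on $m$. Put
\[
g=g_0+2,\qquad m=2g+2.
\]

Let $\Sigma$ be a compact surface of genus $g$ with one boundary circle. Choose in its interior disjoint copies of $\Sigma'$, of discs $D_1,\dots,D_m$, and of a wedge $\Gamma$ of four circles with a regular neighborhood $S_1$ of genus two. Add arcs to $\Gamma\cup\bigcup D_i$ to obtain a set $Z$ for which $\Sigma\setminus Z$ is a collar of $\partial\Sigma$. Let $S$ be $\Sigma$ with an open collar of large area attached.

Choose the area forms so that each $D_i$ has area $a$ and $\Sigma\setminus Z$ has area $y$. Choose the trivialization and the primitives so that $g$ circles as in Lemma \ref{lem:genus} have rotation number zero and $\int\lambda_\xi=0$. We may take $S_1$ thin and $\lambda_\xi|_{S_1}$ independent of $\xi$. Since $ma+y+2gy=3mb-y$, Lemma \ref{lem:genus} gives
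\begin{equation}\label{eq:first}
[\Sigma]=\sD(3mb-y)-2g\sd.
\end{equation}

We now estimate the same class using a connection. Take polar coordinates $(s,\theta)$ near $D_i$. Since $a>2b$, there is a function $\rho(s)$ with $\rho=0$ near $0$, $\rho=1$ near $a$, and $0\leq\rho'<1/(2b)$. Choose a $1$-form $\alpha_i$ on the complement of $\Sigma'$ with these properties:
\begin{itemize}
\item it is $\rho(s)\,d\theta$ near $D_i$ and is closed outside $D_i$;
\item it is the boundary form $d\theta$ near $\partial\Sigma'$;
\item it vanishes on $S_1$, near the other discs, and near the closure of $S\setminus\Sigma$.
\end{itemize}
Let $A^i_\tau$ be the flat connection on $\Sigma'$, acting on the $i$-th torus, extended by $\chi(\tau)H_i\alpha_i$. Put $A_\tau=\sum_iA^i_\tau$.

The summands act on different factors. Hence $A_\tau$ is flat outside the discs, and its curvature on $D_i$ is $\chi(\tau)H_i\rho'\,ds\wedge d\theta$. As $H_i>-2b$, all the forms $d(\lambda+A_\tau)$ are symplectic. Let $V'$ be $V(S)$ with primitive $\lambda+A_1$, framed by continuity. Moser's flow preserves $\xi$ and is supported over the interior of $\Sigma$. It is a framed isomorphism $V(S)\to V'$ that preserves $f_\Sigma$. So we may compute $[\Sigma]$ on $V'$.

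There, (R1) gives $[\Sigma]=[Z]+[f_\Sigma-f_Z]$. Up to a small error, $f_Z$ dominates the sum of $f_\Gamma$ and the $m$ functions $\eta_\nu(s-a)$ near the discs. These have disjoint supports. The class of $f_\Gamma$ is $[\Gamma]$, because $A_1=0$ on $S_1$. Near $D_i$, the map \eqref{eq:straight} is a framed embedding into $V(\C)$, and it turns $\eta_\nu(s-a)$ into $\eta_\nu(s-H_i-a)$. By Lemma \ref{lem:gain},
\[
[Z]\geq[\Gamma]+m(3\st-\sd).
\]

Cut the collar $\Sigma\setminus Z$ along an arc to get an open disc $O$ of area $y$. Then $f_\Sigma-f_Z\geq1_O\cdot(1-f_{\partial O})$. Where the connection is flat, the Hamiltonian flow of a function on $S$ covers its flow on $S$. So Lemma \ref{lem:disc} and (R3) let us move the last function, within $S\setminus\bigcup D_i$, to a round disc in $S\setminus\Sigma$. The connection vanishes there, so its class is $\sD^\circ(y)$. We have shown that
\[
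[\Sigma]\geq[\Gamma]+m(3\st-\sd)+\sD^\circ(y).
\]
Compare this with \eqref{eq:first}. Using $m-2g=2$ and then \eqref{eq:half}, \eqref{eq:super} and \eqref{eq:Jb}, we obtain
\begin{align*}
[\Gamma]&\leq\sD(3mb-y)+2\sd-\sD^\circ(y)-3m\st\\
&=\sD(3mb-y)+\sD(y)-3m\st\leq\sD(3mb)-3m\st\leq0.\qedhere
\end{align*}
\end{proof}

\subsection{Proof of Theorem \ref{thm:handles}}

The manifold $V(S_1)=S_1\times Y$ is a symplectic product. Choose a Darboux cube $X'\subset Y$ on which $\kappa=1$. Shrink $S_1$ to a compact regular neighborhood of $\Gamma$, and fix a square $E'\subset S_1\setminus\Gamma$. By Propositions \ref{prop:wall} and \ref{prop:realize}, the product of $X'$ with
\[
\bigl(S_1\times[-1,0]\times S^1\bigr)\cup\bigl(\Gamma_N\times[-1,N]\times S^1\bigr)
\]
embeds in a fixed compact set $C\subset W$ for every $N$. Here $\Gamma_N$ is a sufficiently thin regular neighborhood of $\Gamma$. On the first part, the embedding is independent of $N$.

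Fix a square $\square\subset(-1,0)\times S^1$. For large $N$, there is a compactly supported Hamiltonian isotopy $h_u$ of $(-1,N)\times S^1$ such that the sets $h_1^j(\square)$, $0\leq j\leq k$, are disjoint. Take its Hamiltonian $K_u$ to vanish for $u$ near $0$ and $1$. Let $\mathcal A=[0,1]\times S^1\subset\Gamma_N$ be an annulus around a non-separating circle, with area form $\varepsilon\,du\wedge d\theta$. For the correct sign,
\[
(u,\theta,z)\mapsto\bigl(u,\ \theta\pm\varepsilon^{-1}K_u(h_u(z)),\ h_u(z)\bigr)
\]
is a symplectomorphism of $\mathcal A\times(-1,N)\times S^1$.

Take the sheets $(S_1\setminus\mathcal A)\times\square$ and $(\Gamma_N\setminus\mathcal A)\times h_1^j(\square)$, $1\leq j\leq k$. Join consecutive sheets by the images of $\mathcal A\times h_1^j(\square)$ under this map. Each sheet has genus one. We obtain an embedding of $X'\times\square\times\Sigma_k$ in $C$, where $\Sigma_k\supset E'$ is connected and has genus at least $k$. Over $E'$ it is independent of $k$.

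Near $C$, write the primitive of $W$ as $\sum_{i=1}^lp_i\,dq_i$, where $q$ is a smooth embedding in $\R^l$. Then $(q,p)$ is a symplectic embedding in $\R^{2l}$. Its normal bundle is stably trivial because $W$ is framed. After increasing $l$ to some $n_0$, the normal bundle is trivial. For each $n\geq n_0$, the symplectic neighborhood theorem embeds the product of $C$ with a small cube in $\R^{2n}$.

Rescale so that the fiber contains a copy of $X$ and $E'$ contains a copy of $E$. The embedding of $X\times E$ is independent of $k$. By the extension after restriction principle \cite{Sc}, one compactly supported Hamiltonian diffeomorphism turns it into the inclusion. Choose $B$ large enough to contain all the images. \qed

\section{Proof of the packing theorem}\label{sec:pack}

Put $X_1=[0,1]^{2n-2}$ and $X=(-1,2)^{2n-2}$. Below, $X_0$ denotes a closed cube in $X_1$ with the same center. We show that handles convert a long thin region into a macroscopic one, and that a long thin region can almost fill the complement of $K$.

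\begin{lemma}\label{lem:transfer}
Suppose that $a_0\vol X_0>a_1>0$. There is $g$ with the following property. Let $S$ be a compact connected surface of genus at least $g$, with disjoint boundary arcs $J_0,J_1$. Attach a disc $T_0$ of area at least $a_0$ along $J_0$. Then there are a disc $T_1$ of area greater than $a_1$, which agrees with $S$ along a subarc $J\subset J_1$, and a symplectic embedding
\[
X_1\times T_1\to(X\times S)\cup(X_0\times T_0).
\]
It is the identity near $X_1\times J$ and meets $X\times J_1$ only there.
\end{lemma}

\begin{proof}
Choose non-negative functions $f_0,f_1\in C_c^\infty(X)$ with equal integrals, such that $\supp f_0\subset X_0$, $f_0<a_0$, and $f_1=a_1$ on $X_1$. They commute. Apply Lemma \ref{lem:flat} to $f_1-f_0$. Let $g$ be the genus of $\Sigma'$, and embed $\Sigma'$ in the interior of $S$.

Choose disjoint squares $R_0,R_1$ outside $\Sigma'$, with Darboux coordinates $0\leq s,\theta\leq\varepsilon$. The side $s=\varepsilon$ of $R_0$ lies in $J_0$, and the side $s=0$ of $R_1$ lies in $J_1$. Let $k(\theta)\geq0$ be a bump function of integral one. Let $\rho(s)$ increase from $0$ to $1$ and be constant near both ends. On $S\setminus\Sigma'$ choose $1$-forms as follows.
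\begin{itemize}
\item $\alpha$ equals $\rho k\,d\theta$ on $R_0$ and vanishes elsewhere.
\item $\alpha_0$ is closed, equals $\alpha$ near $\partial S$, and vanishes on $R_1$.
\item $\alpha_1$ equals $\rho k\,d\theta$ on $R_1$, is closed elsewhere, and vanishes near $\partial S$.
\end{itemize}
By Stokes' theorem, we can arrange that $\alpha_1=-\alpha_0$ is the boundary form of Lemma \ref{lem:flat} near $\partial\Sigma'$. Extend the flat connection by
\[
A_\tau=\chi(\tau)(f_1\alpha_1+f_0\alpha_0)+(1-\chi(\tau))f_0\alpha.
\]
Its curvature is non-negative, and near $\partial S$ it is independent of $\tau$. So $\omega_{A_0}$ and $\omega_{A_1}$ are symplectomorphic relative to the boundary.

By \eqref{eq:straight} on $R_0$, the manifold $(X\times S,\omega_{A_0})$ embeds in $(X\times S)\cup(X_0\times T_0)$. By \eqref{eq:straight} on $R_1$, the manifold $(X\times S,\omega_{A_1})$ contains $X_1\times T_1$, where $T_1=\{0\leq s\leq\varepsilon+a_1k(\theta)\}$.
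\end{proof}

\begin{lemma}\label{lem:reservoir}
Let $T=[0,1]\times[0,a]$ with $a\geq1$. Let $K\subset Q$ be compact with connected complement, and let $v<a-\vol K$. There are a cube $X_0$, a disc $T_0$ that agrees with $T$ along a boundary arc $J$, and a symplectic embedding
\[
X_0\times T_0\to(X_1\times T)\setminus K
\]
of volume greater than $v$. It is the identity near $X_0\times J$, and elsewhere its image lies in the interior.
\end{lemma}

\begin{proof}
Put $d=n-1$. We begin with a halving step. Let $X'\subset\R^{2d}$ be a cube of side $r$, and let $D$ be a disc with a boundary arc $I$. Let $X''$ be the concentric cube of side $(1-\delta)r/2$. We claim that $X''\times D'$ embeds in $X'\times D$, by the identity near $X''\times I$, for a disc $D'$ with
\[
\operatorname{area}D'\geq4^d(\operatorname{area}D-Cr^2),
\]
where $C$ depends only on $d$.

View $D$ as a rectangle of height $r$ with $I$ on its left side. Divide it into a left part, a middle part and a right part, the first two having total area $Cr^2$. Over the left part take $X''$. Over the right part take $4^d$ disjoint translates $X''+e$ inside $X'$. Divide the middle part into $4^d$ horizontal lanes. In the lane assigned to $e$, join $X''$ to $X''+e$ over a thin strip by
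\[
(x,u,s)\mapsto\bigl(x+\rho(u)e,\ u,\ s\pm\rho'(u)\omega(e,x)\bigr),
\]
where $\rho$ rises from $0$ to $1$ and $x$ is measured from the center. For the correct sign this is symplectic. For large $C$ it stays in its lane. The pieces form the product of $X''$ with a disc, which proves the claim.

Iterate with a sequence of $\delta$'s of small sum. If $r^2\ll\operatorname{area}D$, then $X'\times D$ is almost filled by $X_0\times D'$, with $X_0$ as small as we like and the arc $I$ unchanged.

Now almost fill the interior of $(X_1\times T)\setminus K$ by finitely many disjoint boxes $X'_i\times D_i$ of this kind, with the same $r$. Their complement is connected. Join the center of each $X'_i\times I_i$ to the center of $X_1\times J$ by an arc in this complement. We take the arcs disjoint, with distinct endpoints along $J$, and in the planar direction near their ends. Thicken them to symplectic ribbons.

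Since $\Sp(2d,\R)$ is connected, the standard normal trivializations at the two ends of a ribbon extend along it. By the relative symplectic neighborhood theorem, the products of the ribbons with a sufficiently small cube $X_0$ embed disjointly, and in the standard way near the ends. Fill the boxes using this same $X_0$. Let $T_0$ be the union of a thin strip along $J$, the ribbons, and the discs $D_i'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pack}]
Take $B$ from Theorem \ref{thm:handles}, for the cube $X$ and $E=[-2,2]^2$. Put $a_j=2-j/N$ for $1\leq j\leq N$. For $j<N$, Lemma \ref{lem:reservoir} fills a volume greater than $a_{j+1}$ in $(X_1\times[0,1]\times[0,a_j])\setminus K$. Let $g_j$ be the genus that Lemma \ref{lem:transfer} requires to convert this region into $X_1$ times a disc of area greater than $a_{j+1}$. These numbers depend only on $K$ and $N$.

Take $k\geq\sum g_j$. In $\Sigma_k$ choose a chain of compact connected subsurfaces
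\[
S_N,\ S_{N-1},\ \dots,\ S_1,\ T^1,
\]
in which consecutive members meet along boundary arcs. Here $S_N$ is a disc in $E$ containing $[0,1]^2$, the surface $S_j$ has genus $g_j$ for $j<N$, and $T^1$ is a disc of area $3$.

We construct discs $T^j$ of area greater than $a_j$, attached to $S_j$, and embeddings
\[
e_j\colon\bigl(X\times(S_N\cup\dots\cup S_j)\bigr)\cup(X_1\times T^j)\to B
\]
that agree with the given embedding on the first part. The given embedding provides $e_1$.

Suppose that $e_j$ has been constructed. Place $[0,1]\times[0,a_j]$ inside $T^j$, and let $K_j$ be the image under $e_j$ of the resulting copy of $K$. If $j<N$, fill the complement of this copy by $X_0\times T_0$, and connect $T_0$ to $S_j$ by a band in $T^j$. Lemma \ref{lem:transfer} replaces $(X\times S_j)\cup(X_0\times T_0)$ by $X_1\times T^{j+1}$, attached to $S_{j+1}$. This defines $e_{j+1}$. Its image lies in that of $e_j$ and misses $K_j$. Hence the sets $K_j$ are pairwise disjoint.

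Finally, the two unit squares in the connected surface $S_N\cup\dots\cup S_j\cup T^j$ are isotopic through area-preserving embeddings. Multiply by $X_1$ and apply $e_j$. This gives an isotopy of symplectic embeddings of a cube in $B$, starting at the inclusion. It extends to a Hamiltonian isotopy of $B$, which takes $K$ to $K_j$.
\end{proof}

\section{Proofs of Theorems \ref{thm:main} and \ref{thm:diffuse}}\label{sec:main}

Throughout this section, $G=\Ham(Q)$ and $n\geq2$.

\subsection{Packing implies diffuseness}

\begin{proposition}\label{prop:diffuse}
Let $n\geq n_0$, and let $B$ be as in Theorem \ref{thm:pack}. The restriction to $G$ of any homogeneous quasi-morphism on $\Ham(B)$ is diffuse.
\end{proposition}

\begin{proof}
For a compact set $K\subset Q$, let $G_K$ consist of the elements of $G$ supported in $K$. Let $\widehat K$ be the union of $K$ with the bounded components of its complement. If $\vol\widehat K<1/N$, take $N$ disjoint conjugates of a pair $f,g\in G_K$ and multiply them. The value of $c$ on the resulting pair is $Nc(f,g)$. Hence
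\begin{equation}\label{eq:hull}
\mu\text{ has defect at most }\Delta/N\text{ on }G_K\text{ if }\vol\widehat K<1/N.
\end{equation}
We must replace $\widehat K$ by $K$ here.

Let $L\subset Q$ be a compact set of Hausdorff dimension at most two, and let $L_\delta$ be its closed $\delta$-neighborhood. Such a set does not separate any connected open set, so $\vol\widehat{L_\delta}\to0$. The same holds for finite unions of images of $L$. By \eqref{eq:hull} and Lemma \ref{lem:qm}(2), for each fixed $f\in G$,
\begin{equation}\label{eq:trace}
\sup\{|c(e,f)|\mid e\in G_{L_\delta}\}\to0\qquad(\delta\to0).
\end{equation}

Now let $K$ be a finite union of closed cubes with $\vol K<1/N$. Choose a point $p_j$ in each component of $Q\setminus K$. We claim that every element of $[G_K,G_K]$ is generated by a Hamiltonian that vanishes near these points.

Indeed, configuration spaces of points in $Q$ are simply connected. So each $h\in G_K$ is the end of a Hamiltonian isotopy fixing all the $p_j$. Cut off its Hamiltonian in tiny balls around the $p_j$, and let $z$ be the resulting time-one map. Then $z$ commutes with $G_K$ and is the identity near the $p_j$. Moreover, $z^{-1}h$ is generated by a Hamiltonian vanishing near the $p_j$. For two elements $h_1,h_2$, we can choose $z_1,z_2$ with disjoint supports. Then $[h_1,h_2]=[z_1^{-1}h_1,z_2^{-1}h_2]$, which proves the claim.

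Let $f,g\in[G_K,G_K]$, and choose such Hamiltonians for them. Let $\mathcal T\subset Q$ be a tree through all the $p_j$, and let $L$ be the union of its traces under the two isotopies. Cut off the Hamiltonians to $L_\delta$. We obtain $e,e'\in G_{L_\delta}$ such that $f'=e^{-1}f$ and $g'=e'^{-1}g$ are the identity near $\mathcal T$. The maps $e,e'$ are the identity on a neighborhood of the $p_j$ that does not depend on $\delta$.

By \eqref{eq:hull} and \eqref{eq:trace}, $c(f',g')\to c(f,g)$ as $\delta\to0$. Put $K'=\supp f'\cup\supp g'$. Fix a compact subset of $Q\setminus(K\cup L)$. For small $\delta$, each of its points can be joined to some $p_j$ outside $K'$, and from there along $\mathcal T$ to the unbounded component. Therefore $\vol\widehat{K'}<1/N$ for small $\delta$, and \eqref{eq:hull} gives $|c(f,g)|\leq\Delta/N$.

By Lemma \ref{lem:qm}(1), the defect on $G_K$ is at most $\Delta/N$. Every compact subset of $Q$ with volume less than $1/N$ lies in such a union of cubes.
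\end{proof}

\subsection{Perturbations at small scales}

Let $r\to0$ through powers of $1/2$. A family $\lambda_r\in G$ is \emph{negligible} if it is generated by Hamiltonians $H_r$, supported in a fixed compact subset of $Q$, with
\[
r^{|\alpha|-2}\sup|\partial^\alpha H_r|\to0\quad\text{for every spatial multi-index }\alpha.
\]
Negligible families are closed under products and under conjugation by a fixed element of $G$.

\begin{lemma}\label{lem:negligible}
For any homogeneous quasi-morphism on $G$, any $f,g\in G$ and any negligible families $\lambda_r,\lambda'_r$, we have $c(f\lambda_r,g\lambda'_r)\to c(f,g)$.
\end{lemma}

\begin{proof}
Let $\theta^t$ be a radial Hamiltonian flow in the unit ball with $\Cal(\theta^t)=t$. Let $\theta_r^t$ be its copy in a ball of radius $r$ in $Q$, so that $\Cal(\theta_r^t)=r^{2n+2}t$. The value $\mu(\theta_r^t)$ does not depend on the center and is additive in $t$. Subtracting an additive function of $\Cal$ does not change $c$. So we may assume that $\mu(\theta_{r_0}^t)=0$ for all $t$, for one small $r_0$.

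For concentric copies, $w^t=\theta_{2r}^t\theta_r^{-4^{n+1}t}$ has zero Calabi invariant. By Theorem \ref{thm:ed} and scaling, for $|t|\leq1$ it is a product of a uniformly bounded number of commutators in a ball of radius $3r$. The cube $Q$ contains a constant times $r^{-2n}$ disjoint such balls. Commutators with disjoint supports merge into one, so $|\mu(w^t)|\leq Cr^{2n}$.

A bounded additive function is linear. By induction on $r$, we get $\mu(\theta_r^t)=u_rt$, with $4^{n+1}|u_r|\leq|u_{2r}|+Cr^{2n}$. Hence $|u_r|\leq C'r^{2n}$.

Now let $\lambda_r$ be negligible. Fragment it using a periodic partition of unity rescaled by $r$, as in \cite{Ba} or \cite[Section 4]{KO}. This writes $\lambda_r$ as a product of a number of layers that depends only on $n$. Each layer is a product of $O(r^{-2n})$ maps supported in disjoint balls of radius comparable to $r$. After rescaling, these maps tend to the identity in $C^\infty$, uniformly.

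By Theorem \ref{thm:ed}, each of these maps is some $\theta_r^t$ with $|t|\leq1$, multiplied by $m_0$ commutators in its ball. Therefore $\limsup|\mu(\lambda_r)|\leq C''$, with $C''$ independent of the family.

For each $k$, the family $f^{-k}(f\lambda_r)^k$ is negligible. So
\[
k\limsup|\mu(f\lambda_r)-\mu(f)|\leq C''+\Delta,
\]
and hence $\mu(f\lambda_r)\to\mu(f)$. Apply this to $f$, $g$ and $fg$.
\end{proof}

\subsection{Piecewise affine maps}

Let $\mathsf A=\Sp(2n,\Q)\ltimes\Q^{2n}$. Let $\cF$ be the group of measurable bijections of $Q$, modulo null sets, that are piecewise given by elements of $\mathsf A$. The linear part of such a map is defined almost everywhere. Give $\cF$ the bi-invariant metric $\vol\{g\neq g'\}$. Let $\cP\subset\cF$ be the subgroup of piecewise translations. Since $\Q^{2n}$ acts ergodically, any two measurable sets of the same finite volume differ by a piecewise rational translation.

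Call $f\in G$ a \emph{$\delta$-approximation} of $g\in\cF$ if there is an open set $U$ with $\vol(Q\setminus U)<\delta$ such that $f|_U$ is locally given by elements of $\mathsf A$ and $\vol\{x\in U\mid f(x)\neq g(x)\}<\delta$. Approximations can be inverted and multiplied, and the errors add. If $f$ and $f'$ are $\delta$-approximations of the same map, then $\vol\supp(f^{-1}f')<4\delta$.

\begin{lemma}\label{lem:approx}
Every element of $\cF$ has $\delta$-approximations for all $\delta>0$. The permutations of the cubes of rational grids are dense in $\cP$.
\end{lemma}

\begin{proof}
The approximable elements form a closed subgroup. Consider two adjacent grid cubes. Their union is the product of a rectangle in a symplectic coordinate plane with a cube. A Hamiltonian diffeomorphism of the rectangle exchanges slightly shrunken copies of its two halves by translations. Cut off its Hamiltonian near the boundary of the other factor. This approximates the exchange of the two cubes. Hence all grid permutations are approximable.

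Next, let $\gamma\in\mathsf A$, and let $C$ be a sufficiently small rational cube with $C$ and $\gamma C$ disjoint and contained in $Q$. Choose a rational translate $C'$ disjoint from both. Choose $\phi\in G$ equal to $\gamma$ on $C$ and to the identity on $C'$. Conjugate the exchange of $C$ and $C'$ first by $\phi$ and then by that exchange itself. This shows that the involution given by $\gamma$ on $C$ and by $\gamma^{-1}$ on $\gamma C$ is approximable.

By regularity of Lebesgue measure, every involution in $\cF$ is a limit of finite products of such involutions. By Rokhlin's lemma, every element of $\cF$ is a limit of periodic ones, and a periodic element is a product of two involutions. The same argument inside $\cP$ proves the second statement.
\end{proof}

Let $\mu$ be diffuse. By Lemma \ref{lem:qm}(2), $c(e,f)\to0$ uniformly in $f$ as $\vol\supp e\to0$. Hence $c(ef,e'g)-c(f,g)\to0$ uniformly as the volumes of the supports of $e$ and $e'$ tend to zero. Taking limits over approximations defines a uniformly continuous bounded cocycle $\bar c$ on $\cF$. It is \emph{homogeneous}, meaning that $\bar c(g^i,g^j)=0$.

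Let $\widehat\cF=\R\times\cF$ have the product
\[
(s,g)(s',g')=(s+s'+\bar c(g,g'),\ gg').
\]
Then $\hat\mu(s,g)=s$ is a homogeneous quasi-morphism with defect cocycle $\bar c$.

A homogeneous cocycle on a finite group vanishes. So $\bar c=0$ on $\cP$ by Lemma \ref{lem:approx}, and $p\mapsto\hat p=(0,p)$ is a homomorphism on $\cP$.

For a set $E\subset Q$ of positive measure, let $\cF_E$ consist of the elements supported in $E$ whose linear part is constant on $E$. Taking the linear part maps $\cF_E$ onto $\Sp(2n,\Q)$, with kernel contained in $\cP$. By Lemma \ref{lem:qm}(2), $\bar c(p,g)=0$ for $p$ in this kernel and $g\in\cF_E$. Thus $\bar c|_{\cF_E}$ descends to a bounded homogeneous cocycle $c_E$ on $\Sp(2n,\Q)$.

Lifts of commuting elements of $\cF$ commute. Indeed, their commutator $z$ is central and $z^k$ is a commutator for all $k$, so $\hat\mu(z)=0$. Consequently, $\bar c$ is additive on products over disjoint sets, and $c_{E\sqcup E'}=c_E+c_{E'}$. Conjugation by $\cP$ shows that $c_E$ depends only on $\vol E$. Since it is bounded,
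\begin{equation}\label{eq:linear}
c_E=\vol(E)\,c_Q.
\end{equation}

\begin{lemma}\label{lem:vanish}
If $c_Q=0$, then $\mu$ is a homomorphism.
\end{lemma}

\begin{proof}
We first show that $\bar c=0$. By continuity, it suffices to work in the subgroup of maps with finitely many linear parts. By \eqref{eq:linear}, $\hat\mu$ is a homomorphism on the preimage of $\prod_{E\in\mathcal E}\cF_E$, for every finite partition $\mathcal E$ of $Q$.

Given $\hat g$ over $g$, choose $\mathcal E$ so that the linear part of $g$ is constant on each member. Choose $p\in\cP$ with $p(E)=g(E)$ for all $E\in\mathcal E$. Then $p^{-1}g\in\prod\cF_E$. Put $\mu'(\hat g)=\hat\mu(\hat p^{-1}\hat g)$. If $p'$ is chosen for a refinement of $\mathcal E$, then $p^{-1}p'\in\cP\cap\prod\cF_E$, so it gives the same value. Thus $\mu'$ is well defined.

Given $\hat g$ and $\hat h$, choose $\mathcal E$ adapted to $h$ with $h\mathcal E$ adapted to $g$. Let $q$ and $p$ be the corresponding choices for $h$ and $g$. Then $pq$ is a valid choice for $gh$, and
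\[
(\hat p\hat q)^{-1}\hat g\hat h=\bigl(\hat q^{-1}(\hat p^{-1}\hat g)\hat q\bigr)\bigl(\hat q^{-1}\hat h\bigr).
\]
Both factors lie over $\prod_{E\in\mathcal E}\cF_E$. So $\mu'$ is a homomorphism. It is at bounded distance from the homogeneous function $\hat\mu$, and therefore equals it. This proves that $\bar c=0$.

Now fix $f\in G$ and $\delta>0$. For each cube $C$ of the grid of side $r$ that meets $\supp f$, choose $\gamma_C\in\mathsf A$ whose value and derivative at the center are within $r^2$ of those of $f$. After rescaling $C$ to unit size, $f^{-1}\gamma_C$ tends to the identity in $C^\infty$, uniformly in $C$.

Cut off the local Hamiltonians of these maps. We obtain a negligible family $\lambda_r$ with $f\lambda_r=\gamma_C$ on the concentric cube of side $(1-\delta)r$, for each $C$. On the remaining grid cubes, $f\lambda_r$ is the identity. Completing this piecewise affine map by piecewise translations shows that $f\lambda_r$ is a $2n\delta$-approximation of an element of $\cF$.

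Do the same for $g\in G$. Since $\bar c=0$, the number $c(f\lambda_r,g\lambda'_r)$ tends to zero as $\delta\to0$, uniformly in small $r$. By Lemma \ref{lem:negligible}, $c(f,g)=0$.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{thm:diffuse}]
The group $\Sp(2n,\Q)$ is boundedly generated by its root subgroups, whose elements are commutators. So it has no non-zero homogeneous quasi-morphism. Hence the bounded homogeneous cocycles on it inject into $H^2(\Sp(2n,\Q);\R)$.

Borel and Yang \cite{BY} proved that the real cohomology of the group of rational points of a simply connected almost simple $\Q$-group equals the continuous cohomology of its group of real points. For $\Sp(2n)$, this is one-dimensional in degree two.

Thus $\mu\mapsto c_Q$ is a linear map from the diffuse quasi-morphisms to a space of dimension at most one. By Lemma \ref{lem:vanish}, its kernel consists of homomorphisms. The Ruelle invariant is diffuse and is not a homomorphism. So $\mu-\beta\Ru$ is a homomorphism for some $\beta$. It factors through $\Cal$, because $\ker\Cal=[G,G]$.
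\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Translate and rescale so that $Q$ contains $B(1)$. Choose $R$ so that $B(R)$ contains the ball of Theorem \ref{thm:pack}. Then apply Proposition \ref{prop:diffuse} and Theorem \ref{thm:diffuse}.
\end{proof}

\section{Proofs of the corollaries}\label{sec:cor}

\begin{proof}[Proof of Corollary \ref{cor:closed}]
Apply Theorem \ref{thm:main} after rescaling. On a closed manifold, $\mu$ is $C^\infty$-continuous \cite[Corollary 1.4]{Ed1}. Restricting to a radial flow shows that $\mathfrak a$ is continuous, and hence linear.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:scl}]
By Theorem \ref{thm:main}, every homogeneous quasi-morphism $\mu$ on $\Ham(M)$ equals $\beta(\mu)\Ru$ on the kernel of $\Cal$ in $\Ham(B)$. Bavard duality gives the formula with $C=\sup_\mu|\beta(\mu)|/2\Delta(\mu)$. This is finite, since some element of that kernel has non-zero Ruelle invariant and finite commutator length. If $M$ is a ball, then $\Ru$ is defined on $\Ham(M)$, so $C>0$.
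\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:frag}]
Work in the chart $B(4Rr)$. Choose a ball in $B(r)\setminus\supp\phi$ so small that it has a Hamiltonian image in $U$. By \eqref{eq:radial}, it supports a map $\theta$ with the same Calabi and Ruelle invariants as $\phi$.

The maps $\phi$ and $\theta$ commute, so both invariants vanish on $\phi\theta^{-1}$. By Theorem \ref{thm:main} and Bavard duality, $\phi^k\theta^{-k}$ is a product of $o(k)$ commutators in $\Ham(B(Rr))$.

Let $h\in\Ham(M)$ displace $B(Rr)$. Each of these commutators is a product of four conjugates of $h^{\pm1}$ \cite{BIP}. Since $\|\theta^k\|_U\leq1$, we get $\|\phi^k\|_U\leq1+4\|h\|_U\cdot o(k)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:lag}]
A closed Lagrangian submanifold has volume zero, and its complement is connected because $n\geq2$. By the choice of $R$, Theorem \ref{thm:pack} applies for every $N$.
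\end{proof}

\section{Problems}

Theorem \ref{thm:diffuse} holds for all $n\geq2$. The restriction on the dimension enters only through Theorem \ref{thm:handles}.

\begin{problem}
Does Theorem \ref{thm:main} hold for $n=2$ or $n=3$?
\end{problem}

Corollary \ref{cor:frag} gives sublinear growth. It does not give the uniform bound that would be the analogue of Le Roux's fragmentation property \cite{LR}.

\begin{problem}
For $n\geq n_0$, is $\|\cdot\|_U$ bounded on $\Ham(B)$ for every small ball $B$ and every non-empty open set $U$?
\end{problem}

Our results are local, and a quasi-morphism may vanish on all small balls without being zero.

\begin{problem}
Is there a closed symplectic manifold of positive dimension whose Hamiltonian diffeomorphism group has no non-zero homogeneous quasi-morphism?
\end{problem}

\end{document}
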